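# Torsion-free groups that do not act on manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite, finitely presented, torsion-free group that has no nontrivial action by homeomorphisms on any compact manifold or on any Euclidean space. This answers a question of Fisher and Silberman and, for the plane, a question of K. Mann. The obstruction already occurs among virtually abelian groups: for each connected manifold $M$ with finite-dimensional mod 2 homology, the fundamental group of some closed flat manifold does not embed in $\operatorname{Homeo}(M)$. It follows that there are torsion-free higher-rank lattices, both cocompact and non-cocompact, all of whose actions on $M$ have finite image.

## 1. Introduction

Manifolds are topological, Hausdorff and second countable, and may have boundary. All actions are by homeomorphisms. We write
$$\beta(M)=\dim_{\mathbb F_2}H_*(M;\mathbb F_2).$$
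This number is finite for compact manifolds, for their interiors, and for contractible manifolds.

### The problem and previous results

Bavard and Walker [BW] motivate their study of big mapping class groups with a question of K. Mann:

> Does there exist a finitely generated group which is torsion free and which does not act on the plane by homeomorphisms?

Fisher and Silberman [FS, §4.2] had asked for a finitely generated, or even finitely presented, torsion-free group with no nontrivial action on any compact manifold. They pointed out that no obstruction was known beyond dimension one. The problem is also discussed in [MR] and is the motivation for [KL].

To my knowledge, no countable torsion-free group has been shown not to embed in $\operatorname{Homeo}(M)$ for even one manifold $M$ of dimension at least two. The best previous results each need an additional hypothesis.

* **Dimension one.** Orderability gives obstructions. These apply to higher-rank lattices by work of Witte Morris [Wi] and Deroin–Hurtado [DH].
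* **Torsion.** L. N. Mann and Su [MS] bound the rank of an elementary abelian $p$-group acting faithfully on a given compact manifold. This gives groups with torsion that do not act on compact manifolds [FS, §4.1]. Bridson and Vogtmann [BV] use torsion to rule out actions of $\mathrm{SL}_s(\mathbb Z)$ on spheres and acyclic manifolds of small dimension. These methods do not apply to torsion-free subgroups of finite index; see [Ye, §3].
* **Differentiability.** There are obstructions to smooth volume-preserving actions [FS] and to $C^1$ planar actions with a bounded orbit [Ca]. For lattices there is the work of Brown, Fisher and Hurtado on Zimmer's conjecture [BFH].
* **Restricted dynamics.** Le Roux [LR] found torsion-free groups with no *free* action on the plane. Koberda and Lodha [KL] showed that a generic torsion-free group has no *locally moving* action.

In the other direction, Hyde [Hy] showed that the group of homeomorphisms of the disc fixing its boundary is not left-orderable. So the one-dimensional obstruction fails even there.

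### New results

**Theorem A.** *There is an infinite, finitely presented, torsion-free group $\Gamma$ such that every action of $\Gamma$ on a manifold $M$ with $\beta(M)<\infty$ is trivial. In particular, $\Gamma$ has no nontrivial action on any compact manifold or on any $\mathbb R^n$.*

This answers both questions. Some finiteness assumption is necessary, since every countable group acts freely on a connected surface, as the deck group of a covering.

Theorem A follows from a torsion-free analogue of the Mann–Su theorem. A *Bieberbach group* is a finitely generated, torsion-free, virtually abelian group. These are exactly the fundamental groups of closed flat manifolds [Cha]. For a group $G$ and a set $S\subseteq\{1,\dots,r\}$, let
$$\Delta_S:G\to G^r$$
send $g$ to the tuple with entry $g$ at the positions in $S$ and entry $1$ elsewhere.

**Theorem B.** *For each $n\ge1$ there is an explicit nontrivial Bieberbach group $B_n$ with the following property. For each $\beta$ there is an integer $r=r(n,\beta)$ such that, if $M$ is a connected $n$-manifold with $\beta(M)\le\beta$, the kernel of every homomorphism*
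$$B_n^{\,r}\longrightarrow\operatorname{Homeo}(M)$$
*contains $\Delta_S(B_n)$ for some nonempty $S$. In particular, the Bieberbach group $B_n^{\,r}$ does not act faithfully on $M$.*

We also show that $B_n$ itself has no nontrivial action on the closed $n$-ball fixing the boundary pointwise (Corollary 4.4).

Theorem B applies to the topological Zimmer program. Put
$$f_{p,q}=x_1^2+\dots+x_p^2-\sqrt2\,(y_1^2+\dots+y_q^2).$$
Then $\mathrm{SO}(f_{p,q};\mathbb Z[\sqrt2])$ is a cocompact lattice in $\mathrm{SO}(p,q)$; see [WM].

**Theorem C.** *For all $n$ and $\beta$ there is an integer $k$ such that each of the lattices*
$$\mathrm{SL}_s(\mathbb Z)\ \ (s>2k),\qquad \mathrm{Sp}_{2s}(\mathbb Z)\ \ (s\ge 2k),\qquad \mathrm{SO}(f_{p,q};\mathbb Z[\sqrt2])\ \ (p>q\ge k)$$
*has a torsion-free finite-index subgroup all of whose actions on connected $n$-manifolds $M$ with $\beta(M)\le\beta$ have finite image.*

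Theorem C does not prove the topological Zimmer conjecture, which concerns every finite-index subgroup and predicts sharp dimension bounds. It appears to give the first torsion-free lattices for which the conclusion of that conjecture is known on a manifold of dimension at least two.

### The idea

Suppose that $a$ and $b$ are increasing homeomorphisms of the line with $aba^{-1}=b^{-1}$. Then $\operatorname{Fix}(a)\subseteq\operatorname{Fix}(b)$. A cycle of such relations forces all the generators to have the same fixed set. On a complementary interval $b$ has no fixed point, so $a$ cannot conjugate it to its inverse. Hence the action is trivial.

We carry out this argument in dimension $n$. The element $a$ is replaced by a torsion-free group $K$ that inverts $b$ through a character $\varepsilon\in H^1(K;\mathbb F_2)$, chosen so that a high power of $\varepsilon$ is nonzero. A Borsuk–Ulam argument applied to the pairs $\{x,bx\}$ gives $\operatorname{Fix}(K)\subseteq\operatorname{Fix}(b)$. An argument with Steenrod squares replaces the complementary interval.

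Both steps require certain characteristic classes of the action to vanish. We arrange this by restricting an action of a large direct power to a suitable diagonal subgroup, which is found using Chevalley's theorem on polynomial equations over finite fields.

The cohomological arguments are modelled on Borel's approach to Smith theory. For finite groups, Steenrod operations were used to recover the cohomology of fixed sets by Dwyer and Wilkerson [DW]. The cyclic pattern of relations recalls Higman's group with no nontrivial finite quotients.

## 2. Untwisted actions

The interior of a manifold is dense, invariant under all homeomorphisms, and homotopy equivalent to the manifold. So it suffices to treat manifolds without boundary. **In §§2–5, $M$ is a connected manifold without boundary, of dimension $n\ge1$, and $d=2n+1$.**

### Cohomological conventions

We use Čech (equivalently, Alexander–Spanier) cohomology with coefficients in $\mathbb F_2$. All spaces are locally compact and metrizable. On manifolds this is singular cohomology. We use the following standard properties of compactly supported cohomology; see [Br].

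* If $Z\subseteq Y$ is closed, there is a long exact sequence of $H^*(Y)$-modules
$$\cdots\to H_c^j(Y\smallsetminus Z)\to H_c^j(Y)\to H_c^j(Z)\to H_c^{j+1}(Y\smallsetminus Z)\to\cdots.$$
* The Künneth formula gives $H_c^*(Y\times Y')=H_c^*(Y)\otimes H_c^*(Y')$.
* Steenrod squares act on $H_c^*$. They are natural for proper maps and satisfy the Cartan formula. We have $\mathrm{Sq}^0=\mathrm{id}$. If $x$ has degree $j$, then $\mathrm{Sq}^jx=x^2$ and $\mathrm{Sq}^ix=0$ for $i>j$. In particular, the total square $\mathrm{Sq}=\sum_i\mathrm{Sq}^i$ is injective.

Let $\mathcal M$ be the class of fundamental groups of closed, connected, aspherical smooth manifolds. It contains the Bieberbach groups and is closed under finite products. For $G\in\mathcal M$, choose such a manifold $BG$, with universal cover $EG$. The algebra $H^*(G)=H^*(BG)$ is finite-dimensional and satisfies Poincaré duality.

For a $G$-space $Y$, put
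$$Y_G=(EG\times Y)/G.$$
This is a bundle over $BG$ with fibre $Y$. Thus $H^*(Y_G)$ and $H_c^*(Y_G)$ are $H^*(G)$-modules. The Leray spectral sequences
$$H^p(G;H^q(Y))\Rightarrow H^{p+q}(Y_G),\qquad H^p(G;H_c^q(Y))\Rightarrow H_c^{p+q}(Y_G)\tag{2.1}$$
are spectral sequences of $H^*(G)$-modules.

A homomorphism $\varphi:G'\to G$ and a $\varphi$-equivariant map $Y'\to Y$ induce a map $Y'_{G'}\to Y_G$. When $Y'\to Y$ is the identity, the induced map is proper, because $BG'$ is compact. The spectral sequences (2.1) are natural for these changes of group.

We have $H_c^n(M)=\mathbb F_2$ and $H_c^q(M)=0$ for $q>n$. For an action of $G$ on $M$, the top row of the second spectral sequence therefore gives an $H^*(G)$-linear map
$$\pi_!:H_c^{*+n}(M_G)\to H^*(G),$$
called integration along the fibre. On $H_c^n(M_G)$ it is restriction to a fibre.

### The definition

Let
$$\widetilde C=\{(x,y)\in M\times M:x\ne y\},\qquad C=\widetilde C/\tau,$$
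where $\tau$ exchanges the coordinates. An action of $G$ on $M$ induces actions on $\widetilde C$ and $C$. Let $t\in H^1(C_G)$ be the class of the double cover $\widetilde C_G\to C_G$.

**Definition 2.1.** An action of $G\in\mathcal M$ on $M$ is *untwisted* if the following two conditions hold.

* **(U1)** $t^d=0$ in $H^*(C_G)$.
* **(U2)** There is a class $u\in H_c^n(M_G)$ that restricts to the generator of $H_c^n(M)$ and satisfies $\mathrm{Sq}\,u=u$.

By naturality, each condition is independent of the choice of $BG$ and is preserved by precomposing the action with a homomorphism $G'\to G$ between groups in $\mathcal M$.

**Example 2.2.** If the bundle $M_G\to BG$ is topologically trivial, then the action is untwisted. Indeed, $t$ is then pulled back from the $2n$-manifold $C$. For $u$ we take the pullback of the generator of $H_c^n(M)$ under the projection $BG\times M\to M$.

## 3. The groups

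### Real Bott manifolds

For $p\ge0$, let
$$K_p=\langle a_1,\dots,a_p\mid a_ia_ja_i^{-1}=a_j^{-1}\text{ for }i<j\rangle.$$
Let $\varepsilon_p:K_p\to\mathbb Z/2$ send every generator to $1$. We regard it as a class in $H^1(K_p)$. The next lemma is a standard calculation with real Bott manifolds.

**Lemma 3.1.** *The group $K_p$ belongs to $\mathcal M$, and $\varepsilon_p^{\,p}\ne0$.*

*Proof.* We use induction, starting with a point for $p=0$. Let $L$ be the real line bundle over $BK_{p-1}$ with $w_1(L)=\varepsilon_{p-1}$. Let $P$ be the projectivization of $L\oplus\mathbb R$.

The manifold $P$ is a circle bundle over $BK_{p-1}$, so it is closed and aspherical. The line $L$ defines a section, and the orientation character of the fibre is $\varepsilon_{p-1}$. Hence
$$\pi_1P=\mathbb Z\rtimes_{\varepsilon_{p-1}}K_{p-1}=K_p.$$

The tautological line bundle on $P$ is nontrivial on a fibre and restricts to $L$ on the section. Its first Stiefel–Whitney class is therefore $\varepsilon_p$. By the projective bundle formula, $H^*(K_p)$ is free over $H^*(K_{p-1})$ with basis $1,\varepsilon_p$, and $\varepsilon_p^2=\varepsilon_{p-1}\varepsilon_p$. It follows that
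$$\varepsilon_p^{\,p}=\varepsilon_{p-1}^{\,p-1}\varepsilon_p\ne0.\qquad\square$$

### The group $B_n$

Let $D$ be the infinite dihedral group of maps $x\mapsto\pm x+a$ with $a\in\mathbb Z$. Consider the following property of a subgroup of $D^k$:

> $(*)$ Every element is either a translation in every coordinate, or a translation by an odd integer in some coordinate.

A subgroup with $(*)$ is torsion-free, so it is a Bieberbach group. If $G\le D^k$ has $(*)$, then so does $G^r\le D^{kr}$.

Set
$$\ell=d^3,\qquad N=\ell+d,\qquad m=3N+1.$$
For $j,k\in\mathbb Z/m$, put
$$A_{j,k}=\{j-N,\dots,j-1\}\ \cup\ \bigl(\{k\}\smallsetminus\{j,\dots,j+N\}\bigr)\ \subseteq\ \mathbb Z/m.$$
This set is disjoint from $\{j,\dots,j+N\}$.

Index the coordinates of $D^{m^2}$ by the pairs $(j,k)$. For $i\in\mathbb Z/m$, define $g_i\in D^{m^2}$ by
$$(g_i)_{j,k}(x)=\begin{cases}x+1&\text{if }i=j,\\ -x&\text{if }i\in A_{j,k},\\ x&\text{otherwise.}\end{cases}$$
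Let $B_n$ be the group generated by the $g_i$.

**Lemma 3.2.** *The group $B_n$ is nontrivial and has property $(*)$. Its generators satisfy*
$$g_i\,g_{i+s}\,g_i^{-1}=g_{i+s}^{-1}\qquad(i\in\mathbb Z/m,\ \ 1\le s\le N).\tag{3.1}$$

*Proof.* Each $g_i$ is nontrivial. We check (3.1) in the coordinate $(j,k)$.

* If $i+s=j$, then $i\in A_{j,k}$, and $x\mapsto-x$ conjugates $x\mapsto x+1$ to its inverse.
* If $i=j$, then $g_{i+s}$ is the identity in this coordinate.
* Otherwise both elements are of the form $x\mapsto\pm x$, and the relation holds.

To prove $(*)$, write $\gamma\in B_n$ as a word in the generators. Let $T\subseteq\mathbb Z/m$ be the set of $i$ for which $g_i$ has odd exponent sum. Then
$$\gamma_{j,k}(x)=(-1)^{|T\cap A_{j,k}|}\,x+a_{j,k},$$
where $a_{j,k}$ is odd exactly when $j\in T$. If $T$ is empty, $\gamma$ is a translation in every coordinate. Otherwise it suffices to find $j\in T$ and $k$ such that $|T\cap A_{j,k}|$ is even.

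Choose $i\in T$. Suppose that some $k\in T$ lies outside $\{i-N,\dots,i+N\}$. Then $A_{i,k}=A_{i,i}\sqcup\{k\}$, so one of the pairs $(i,i)$ and $(i,k)$ works.

In the remaining case $T\subseteq\{i-N,\dots,i+N\}$. Let $j$ be the first element of $T$ in this list. The $3N+1$ residues $i-2N,\dots,i+N$ are distinct, so $T\cap A_{j,j}$ is empty. Thus $(j,j)$ works. $\square$

## 4. Untwisted actions of $B_n$ are trivial

This section uses no finiteness assumption on $M$.

**Lemma 4.1.** *Let $G,K\in\mathcal M$, and suppose that an action of $G$ on $M$ satisfies (U1). Let $\theta:K\to G$ and $\varepsilon:K\to\mathbb Z/2$ be homomorphisms. Suppose that $b\in G$ satisfies*
$$\theta(k)\,b\,\theta(k)^{-1}=b^{(-1)^{\varepsilon(k)}}\qquad(k\in K).$$
*Let $K$ act on $M$ through $\theta$.*

1. *The open set $V=M\smallsetminus\operatorname{Fix}(b)$ is $K$-invariant, and $\varepsilon^d$ maps to zero in $H^*(V_K)$.*
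2. *If $\varepsilon^d\ne0$ in $H^*(K)$, then $\operatorname{Fix}(K)\subseteq\operatorname{Fix}(b)$.*

*Proof.* The set $V$ is invariant because $b$ and $b^{-1}$ have the same fixed points.

Regard $\varepsilon(k)$ as an integer in $\{0,1\}$, and put
$$\varphi(k)=b^{\varepsilon(k)}\theta(k).$$
The identity $\varepsilon(kk')=\varepsilon(k)+(-1)^{\varepsilon(k)}\varepsilon(k')$ holds in $\mathbb Z$. It shows that $\varphi:K\to G$ is a homomorphism.

Define $f:V\to\widetilde C$ by $f(x)=(x,bx)$. We claim that
$$\varphi(k)f(x)=\tau^{\varepsilon(k)}f(kx).\tag{4.1}$$
If $\varepsilon(k)=0$, this holds because $\theta(k)$ commutes with $b$. If $\varepsilon(k)=1$, then
$$\varphi(k)f(x)=(bkx,\,bkbx)=(bkx,\,kx)=\tau f(kx).$$

By (4.1), the map $x\mapsto\{x,bx\}$ from $V$ to $C$ is $\varphi$-equivariant. It therefore induces a map $V_K\to C_G$. Again by (4.1), the pullback of $\widetilde C\to C$ is $V\times\mathbb Z/2$, with $K$ acting on the second factor through $\varepsilon$. Hence $t$ pulls back to the image of $\varepsilon$ in $H^1(V_K)$. Part 1 now follows from (U1).

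A point of $V$ fixed by $K$ would give a section of $V_K\to BK$. The map $H^*(K)\to H^*(V_K)$ would then be injective. This proves part 2. $\square$

The next lemma makes no regularity assumption on the closed set $X$.

**Lemma 4.2.** *Suppose that an action of $K\in\mathcal M$ on $M$ satisfies (U2). Let $X\subsetneq M$ be a closed set fixed pointwise by $K$, and put $W=M\smallsetminus X$. If $y\in H^*(K)$ maps to zero in $H^*(W_K)$, then $y^{2n}=0$.*

*Proof.* Put $R=H^*(K)$, and let $u$ be as in (U2). Since $K$ fixes $X$ pointwise, $X_K=BK\times X$. By the Künneth formula, we can write
$$u|_{X_K}=\sum_{i=1}^s c_i\otimes\xi_i\ \in\ R\otimes H_c^*(X).$$
Here the $\xi_i$ are homogeneous and linearly independent, and $c_i$ is homogeneous of degree $n-\deg\xi_i$. The sum may be empty.

Since $M$ is connected and $W$ is a nonempty open subset, $H_c^n(W)\to H_c^n(M)$ is onto. Also $H_c^{n+1}(W)=0$. The long exact sequence gives $H_c^n(X)=0$. Thus
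$$1\le\deg c_i\le n.$$
Let $J\subseteq R$ be the ideal generated by the $c_i$.

*Step 1: every element of $J$ has vanishing $2n$-th power.* Let $L$ be the linear span of the $c_i$. It is a graded subspace of $R$, concentrated in degrees $1,\dots,n$. The equation $\mathrm{Sq}\,u=u$ and the Cartan formula give
$$\sum_i\mathrm{Sq}(c_i)\otimes\mathrm{Sq}(\xi_i)=\sum_ic_i\otimes\xi_i\ \in\ L\otimes H_c^*(X).$$
The classes $\mathrm{Sq}(\xi_i)$ are linearly independent, because $\mathrm{Sq}$ is injective. Hence $\mathrm{Sq}(c_i)\in L$ for all $i$.

Since $L$ is graded, it is preserved by each $\mathrm{Sq}^j$. In particular, the square of a homogeneous element of $L$ lies in $L$. Let $q$ be the power of $2$ with $n<q\le2n$. Then $c_i^q$ lies in $L$ and has degree greater than $n$, so $c_i^q=0$. The ring $R$ is commutative of characteristic $2$. Therefore, for all $a_i\in R$,
$$\Bigl(\sum_ia_ic_i\Bigr)^q=\sum_ia_i^qc_i^q=0.$$

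*Step 2: $y\in J$.* Suppose not. Choose a linear functional on $R$ that vanishes on $J$ but not on $y$. By Poincaré duality it has the form $a\mapsto\langle ca,[BK]\rangle$ for some $c\in R$. Then $cy\ne0$. Since $J$ is an ideal, every element of $cJ$ pairs trivially with all of $R$. Hence $cJ=0$.

It follows that $cu$ restricts to $\sum_i cc_i\otimes\xi_i=0$ on $X_K$. So $cu$ lies in the image of the $R$-linear map
$$H_c^*(W_K)\to H_c^*(M_K).$$
By hypothesis $y$ annihilates $H_c^*(W_K)$, so $ycu=0$. Integration along the fibre gives
$$yc=\pi_!(ycu)=0,$$
a contradiction. $\square$

**Theorem 4.3.** *Every untwisted action of $B_n$ on a connected $n$-manifold without boundary is trivial.*

*Proof.* For $i\in\mathbb Z/m$, let $X_i$ be the common fixed set of $g_{i+1},\dots,g_{i+d}$. By (3.1), the assignment $a_s\mapsto g_{i+s}$ defines a homomorphism $K_d\to B_n$. Each of $g_{i+1},\dots,g_{i+d}$ conjugates $g_{i+d+1}$ to its inverse, because $d\le N$.

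Since $\varepsilon_d^{\,d}\ne0$, Lemma 4.1(2) gives $X_i\subseteq\operatorname{Fix}(g_{i+d+1})$. Hence $X_i\subseteq X_{i+1}$. The indices are cyclic, so all the $X_i$ are equal. Their common value is
$$X=\operatorname{Fix}(B_n).$$

Suppose that $W=M\smallsetminus X$ is nonempty. Let $K=K_\ell$ act on $M$ through the homomorphism $a_s\mapsto g_s$, and write $\varepsilon=\varepsilon_\ell$. This action satisfies (U2) and fixes $X$ pointwise. Since $X=X_\ell$, we have
$$W=V_1\cup\dots\cup V_d,\qquad V_j=M\smallsetminus\operatorname{Fix}(g_{\ell+j}).$$

Because $N=\ell+d$, each of $g_1,\dots,g_\ell$ conjugates each of $g_{\ell+1},\dots,g_{\ell+d}$ to its inverse. By Lemma 4.1(1), the class $\varepsilon^d$ vanishes on each of the $d$ open sets $(V_j)_K$. It therefore lifts to $H^*(W_K,(V_j)_K)$ for each $j$. The product of these lifts lies in $H^*(W_K,W_K)=0$. Thus $\varepsilon^{d^2}$ vanishes on $W_K$.

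Lemma 4.2 now gives $\varepsilon^{2nd^2}=0$ in $H^*(K_\ell)$. But $2nd^2<d^3=\ell$, so this contradicts Lemma 3.1. Hence $X=M$. $\square$

**Corollary 4.4.** *Every homomorphism $B_n\to\operatorname{Homeo}(\mathbb D^n,\partial\mathbb D^n)$ is trivial. Here the target is the group of homeomorphisms of the closed ball that fix its boundary pointwise.*

*Proof.* By the Alexander trick, the target is a contractible topological group. The associated bundle over the classifying space of $B_n$, with fibre the open ball, is therefore trivial. Apply Example 2.2 and Theorem 4.3. $\square$

## 5. Untwisting an action

**Proposition 5.1.** *For all $G\in\mathcal M$, $n$ and $\beta$, there is an integer $r$ with the following property. If $\beta(M)\le\beta$ and $\rho$ is an action of $G^r$ on $M$, then $\rho\circ\Delta_S$ is untwisted for some nonempty $S\subseteq\{1,\dots,r\}$.*

**Theorem B follows** by taking $G=B_n$ and applying Theorem 4.3 to $\rho\circ\Delta_S$.

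The proposition needs two lemmas. The first uses Chevalley's theorem [Che]: polynomials in $r$ variables over a finite field, with no constant terms and with sum of degrees less than $r$, have a common nonzero root.

**Lemma 5.2.** *Let $G\in\mathcal M$ and $r>s\delta\dim H^*(G)$. Let $c_1,\dots,c_s\in H^*(G^r)$ be homogeneous classes with degrees between $1$ and $\delta$. Then there is a nonempty $S$ such that $\Delta_S^*c_j=0$ for all $j$.*

*Proof.* Encode $S$ by its indicator vector $(z_1,\dots,z_r)\in\mathbb F_2^r$. By the Künneth formula, each $c_j$ is a sum of products $x_1\times\dots\times x_r$ of homogeneous classes. In each product, at least one and at most $\delta$ of the factors have positive degree. We have
$$\Delta_S^*(x_1\times\dots\times x_r)=\Bigl(\prod_{i:\ \deg x_i>0}z_i\Bigr)\,x_1\cdots x_r.$$
Thus each coordinate of $\Delta_S^*c_j$, in a basis of $H^*(G)$, is a polynomial in the $z_i$ of degree at most $\delta$ with no constant term. There are $s\dim H^*(G)$ such polynomials. Chevalley's theorem gives a common nonzero root. $\square$

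**Lemma 5.3.** *If $\beta(M)\le\beta$, the graded vector space*
$$F=H^*(C)\oplus H_c^*(M)$$
*is concentrated in degrees $0,\dots,2n$, and its dimension is bounded in terms of $n$ and $\beta$.*

*Proof.* The assertion about degrees holds because $C$ is a $2n$-manifold. By Poincaré duality, $\dim H_c^*(M)\le\beta$. The long exact sequence for the diagonal in $M\times M$ gives $\dim H_c^*(\widetilde C)\le\beta^2+\beta$. By Poincaré duality, the same bound holds for $H^*(\widetilde C)$.

The Gysin sequence of the double cover contains the exact sequence
$$H^{j-1}(C)\to H^j(C)\to H^j(\widetilde C).$$
By induction, $\dim H^j(C)\le\sum_{i\le j}\dim H^i(\widetilde C)\le\beta^2+\beta$. $\square$

*Proof of Proposition 5.1.* Call a property of actions on $M$ by groups in $\mathcal M$ a *condition* if it is preserved by precomposition with homomorphisms. For conditions $\mathcal P$ and $\mathcal Q$, write $\mathcal P\rightsquigarrow\mathcal Q$ if the following holds:

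> For each $G\in\mathcal M$ there is an $r$ such that, whenever an action $\rho$ of $G^r$ satisfies $\mathcal P$, the action $\rho\circ\Delta_S$ satisfies $\mathcal Q$ for some nonempty $S$.

This relation is transitive. To see this, suppose $\mathcal P\rightsquigarrow\mathcal Q\rightsquigarrow\mathcal R$. Choose $r_2$ for the second relation and the group $G$. Then choose $r_1$ for the first relation and the group $G^{r_2}$. The composition
$$G\xrightarrow{\Delta_{S_2}}G^{r_2}\xrightarrow{\Delta_{S_1}}(G^{r_2})^{r_1}$$
is $\Delta_{S_1\times S_2}$, so $r=r_1r_2$ works.

For an action $\rho$ of a group $G\in\mathcal M$, put
$$h^*(\rho)=H^*(C_G)\oplus H_c^*(M_G).$$
Taking the direct sum of the corresponding spectral sequences (2.1), we obtain a natural spectral sequence of $H^*(G)$-modules
$$E_2=H^*(G;F)\Rightarrow h^*(\rho).$$
Denote its differentials by $\partial_k$. Fix a homogeneous basis $f_1,\dots,f_v$ of $F$. Consider the following properties of $\rho$.

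* $\mathcal P_0$ always holds.
* $\mathcal P_1$ says that the group acts trivially on $F$.
* $\mathcal P_k$, for $k\ge2$, says that $\mathcal P_1$ holds and $\partial_2=\dots=\partial_k=0$.

If $k\ge2$ and $\mathcal P_{k-1}$ holds, then $E_k=H^*(G)\otimes F$. The differential $\partial_k$ is determined by the classes $c_{ij}\in H^k(G)$ defined by
$$\partial_k(1\otimes f_i)=\sum_jc_{ij}\otimes f_j.\tag{5.1}$$
These classes are natural under precomposition, and $\mathcal P_k$ holds exactly when they all vanish. By induction, each $\mathcal P_k$ is a condition. We prove that
$$\mathcal P_0\rightsquigarrow\mathcal P_1\rightsquigarrow\dots\rightsquigarrow\mathcal P_{d}\rightsquigarrow\text{untwisted}.$$

*The first step.* Let $Q=\mathrm{GL}(F)$, a finite group. Since $G$ is finitely generated, $\operatorname{Hom}(G,Q)$ is finite. Take $r>|Q|\cdot|\operatorname{Hom}(G,Q)|$. For any action of $G^r$, there is a set $S$ of exactly $|Q|$ factors that induce the same homomorphism $\psi:G\to Q$. Then $\Delta_S(g)$ acts on $F$ as $\psi(g)^{|Q|}=1$.

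*The steps $\mathcal P_{k-1}\rightsquigarrow\mathcal P_k$ for $2\le k\le d$.* Given an action of $G^r$ satisfying $\mathcal P_{k-1}$, apply Lemma 5.2 to the $v^2$ classes $c_{ij}\in H^k(G^r)$ of (5.1). Any $r>v^2k\dim H^*(G)$ works.

*The last step.* Let $\rho$ be an action of $G^r$ satisfying $\mathcal P_d$. Since $F$ is concentrated in degrees $0,\dots,2n$, all differentials vanish. So each $f_i$ is the restriction to a fibre of a homogeneous class $e_i\in h^*(\rho)$, and the $e_i$ generate $h^*(\rho)$ over $H^*(G^r)$. We can also choose $u\in H_c^n(M_{G^r})$ restricting to the generator of $H_c^n(M)$.

Consider the $n+1$ classes
$$t^d,\quad \mathrm{Sq}^1u,\quad\dots,\quad\mathrm{Sq}^nu\quad\text{in }h^*(\rho).\tag{5.2}$$
They restrict to zero in $F$, because $H^d(C)=0$ and $H_c^j(M)=0$ for $j>n$. Write each of them as $\sum_ic_ie_i$, with homogeneous coefficients $c_i\in H^*(G^r)$ of degree at most $d$. Restricting to a fibre shows that the coefficients of degree zero vanish.

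There remain at most $(n+1)v$ coefficients, with degrees between $1$ and $d$. If $r>(n+1)vd\dim H^*(G)$, Lemma 5.2 gives a nonempty $S$ such that $\Delta_S^*$ kills all of them. All the classes (5.2) then pull back to zero in $h^*(\rho\circ\Delta_S)$. This gives (U1), and it gives (U2) for the pullback of $u$.

There are $d+1$ steps. In each, the exponent depends only on the group to which the step is applied, on $n$, and on an upper bound for $v$. By Lemma 5.3, the final $r$ depends only on $G$, $n$ and $\beta$. $\square$

## 6. Proof of Theorem A

We use the torsion-preserving form of Higman's embedding theorem [Chi, Theorem 2.2]:

> A torsion-free group with a countably generated recursive presentation embeds in a finitely presented torsion-free group.

We also use the standard fact that amalgamated products and HNN extensions of torsion-free groups are torsion-free and contain the original groups.

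*Step 1: an element that acts trivially in every action.* Let
$$\Sigma=\bigoplus_{n\ge1}\ \bigoplus_{i\ge1}B_n.$$
This group is torsion-free and contains every $B_n^{\,r}$. The formulas in §3 give an algorithm deciding whether a word in its natural generators is trivial.

Form a multiple HNN extension $L$ of $\Sigma*\langle z\rangle$, where $\langle z\rangle$ is infinite cyclic. For each word $w$ that is nontrivial in $\Sigma$, add a stable letter conjugating $w$ to $z$. This is legitimate because both elements have infinite order. The group $L$ is torsion-free and has a countably generated recursive presentation. Embed it in a finitely presented torsion-free group $H$.

By Theorem B, any action of $H$ on a connected manifold $M$ with $\beta(M)<\infty$ kills a nontrivial element of $\Sigma$. That element is conjugate to $z$, so the action kills $z$.

*Step 2: making $z$ a normal generator.* This is a variant of the Adian–Rabin construction. Let $x_1,\dots,x_k$ generate $H$, and put $x_0=1$. Let $H'=H*\langle s\rangle$, with $\langle s\rangle$ infinite cyclic, and put $s_i=x_is$. The elements $s_0,\dots,s_k$ generate $H'$. For each $i$ we have $H'=H*\langle s_i\rangle$, so $z$ and $s_i$ freely generate a free group of rank two.

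The trefoil group
$$T=\langle a,b\mid aba=bab\rangle$$
is torsion-free and is normally generated by $a$. The elements $a$ and $b^4$ freely generate a free group of rank two. Indeed, the usual homomorphism $T\to\mathrm{SL}_2(\mathbb Z)$ sends them to
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-4&1\end{pmatrix}.$$
Conjugation by a real diagonal matrix turns this pair into Sanov's free pair, with off-diagonal entries $2$ and $-2$.

For each $i=0,\dots,k$, amalgamate a new copy of $T$ to $H'$ along these free subgroups, identifying $a$ with $z$ and $b^4$ with $s_i$. Call the result $\Gamma$. It is finitely presented and torsion-free. It contains $H$, so it is infinite. Killing $z$ kills every copy of $T$, hence every $s_i$, and hence all of $\Gamma$.

By Step 1, every action of $\Gamma$ on a connected manifold $M$ with $\beta(M)<\infty$ is trivial.

*Step 3: disconnected manifolds.* Every finite group acts faithfully on a connected sphere, so $\Gamma$ has no nontrivial finite quotient. A manifold with $\beta(M)<\infty$ has finitely many components. The group $\Gamma$ therefore preserves each component, and acts trivially on it. $\square$

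## 7. Proof of Theorem C

We need a version of Selberg's lemma in which the torsion-free subgroup is required to contain a given subgroup. Results of this kind, with applications to cusp cross-sections, appear in work of McReynolds [Mc]. We give a direct proof of the case we need.

**Lemma 7.1.** *Let $G\le D^k$ have property $(*)$. If a group $\Lambda\le\mathrm{GL}_\nu(\mathbb Z)$ contains a subgroup isomorphic to $D^k$, then some torsion-free finite-index subgroup of $\Lambda$ contains a subgroup isomorphic to $G$.*

*Proof.* Write $\mathbb Z_2$ for the $2$-adic integers. Let $U_j$ be the kernel of $\mathrm{GL}_\nu(\mathbb Z_2)\to\mathrm{GL}_\nu(\mathbb Z/2^j)$. By Minkowski's lemma, the pro-$2$ group $U_2$ is torsion-free. Put $e=|\mathrm{GL}_\nu(\mathbb Z/4)|$. The set of nontrivial torsion elements of $\mathrm{GL}_\nu(\mathbb Z_2)$ is then
$$\Omega=\{x:x^e=1\}\smallsetminus U_2,$$
which is compact.

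Let $\iota:D^k\to\Lambda$ be injective. Precompose it with the injective endomorphism of $D^k$ that multiplies all translation parts by $e$. We may then assume that $\iota$ maps the translation subgroup $\mathbb Z^k$ into $U_2$. So $\iota$ extends to a continuous homomorphism
$$\hat\iota:\widehat D^k\to\mathrm{GL}_\nu(\mathbb Z_2),\qquad\widehat D=\mathbb Z_2\rtimes\{\pm1\}.$$

This extension is injective. Suppose that its kernel contains an element with nontrivial $i$-th coordinate. Since $\widehat D$ has trivial centre, the commutator of this element with a suitable element of the $i$-th factor is a nontrivial translation in that factor. The kernel is closed, so it contains $2^j\mathbb Z_2$ in that factor for some $j$. This contradicts the injectivity of $\iota$.

Let $\widehat G$ be the closure of $G$ in $\widehat D^k$. The groups $G$ and $\widehat G$ have the same image in $(\mathbb Z/2\times\{\pm1\})^k$. By $(*)$, every element of $\widehat G$ is either a translation in every coordinate, or a translation by a $2$-adic unit in some coordinate. Thus $\widehat G$ is torsion-free.

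The compact groups $\hat\iota(\widehat G)U_j$ decrease to $\hat\iota(\widehat G)$, which is disjoint from $\Omega$. By compactness, one of them is disjoint from $\Omega$. Its intersection with $\Lambda$ is torsion-free, has finite index in $\Lambda$, and contains $\iota(G)$. $\square$

*Proof of Theorem C.* Let $r=r(n,\beta)$ be given by Theorem B, let $m$ be as in §3, and put $k=rm^2$. Then $B_n^{\,r}\le D^k$ has property $(*)$.

We check that each lattice $\Lambda$ in the statement contains $D^k$. The matrices
$$\begin{pmatrix}\pm1&a\\0&1\end{pmatrix},\qquad a\in\mathbb Z,$$
form a copy of $D$. Hence $D^k$ embeds in $\mathrm{GL}_{2k}(\mathbb Z)$. This group embeds in $\mathrm{SL}_s(\mathbb Z)$ for $s>2k$ and in $\mathrm{Sp}_{2s}(\mathbb Z)$ for $s\ge2k$.

For the orthogonal groups, put $\lambda=3+2\sqrt2$ and $\mu=2+2\sqrt2$, so that $\lambda^2-\sqrt2\,\mu^2=1$. The matrices
$$\begin{pmatrix}\lambda&\sqrt2\,\mu\\ \mu&\lambda\end{pmatrix},\qquad\begin{pmatrix}1&0\\0&-1\end{pmatrix}$$
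preserve the form $x^2-\sqrt2\,y^2$. The first has infinite order, and the second conjugates it to its inverse. So they generate a copy of $D$. Use one copy on each pair of variables $(x_i,y_i)$ with $i\le k$, and correct the determinant using the sign of $x_{k+1}$. This embeds $D^k$ in $\mathrm{SO}(f_{p,q};\mathbb Z[\sqrt2])$. That group embeds in $\mathrm{GL}_{2(p+q)}(\mathbb Z)$ by restriction of scalars.

By Lemma 7.1, each $\Lambda$ has a torsion-free finite-index subgroup $\Lambda_0$ containing a copy of $B_n^{\,r}$. By Theorem B, every action of $\Lambda_0$ on a connected $n$-manifold with $\beta(M)\le\beta$ has nontrivial kernel. The kernel is infinite, since $\Lambda_0$ is torsion-free.

Margulis's normal subgroup theorem [Ma] says that a normal subgroup of a lattice in a connected simple Lie group, with finite centre and real rank at least two, is either finite or of finite index. This conclusion passes to finite extensions of such lattices, so it applies to $\Lambda_0$. The kernel therefore has finite index. $\square$
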